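\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\VV}{\mathbb V}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\cc}[1]{\mathcal{#1}}
\newcommand{\mm}[1]{\mathrm{#1}}
\newcommand{\mcrs}{\mathbf{MC}_{\rm rs}}
\newcommand{\loc}{\mathbf{Loc}}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\sm}{\smallsetminus}
\newcommand{\aro}{\longrightarrow}
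\newcommand{\arou}[1]{\stackrel{#1}{\longrightarrow}}

\begin{document}

\title[Riemann--Hilbert over algebraically closed fields]{A functorial Riemann--Hilbert correspondence over algebraically closed fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be an algebraically closed field of characteristic zero, for example $\ov\QQ$. We prove that the regular-singular connections on any smooth $C$-variety, proper or not, form a tensor category equivalent to that of the $C$-linear representations of the topological fundamental group. The equivalences can be chosen at once for all varieties over a given countable subfield, so as to commute with every inverse image and to preserve the dimensions of cohomology groups. They extend to connections with parameters in a complete local $C$-algebra. The first part of the paper reduces the problem, through model theory, to the existence of generic algebraic points in certain families of local systems. The second part finds these points by means of hyperk\"ahler geometry.
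\end{abstract}

\maketitle

\section{Introduction}

Deligne's theorem \cite[II.5.9]{De70} identifies the regular-singular connections on a smooth complex variety with the representations of its fundamental group. Both categories make sense over any algebraically closed field $C$ of characteristic zero. The functor between them does not, since an equation with algebraic coefficients rarely has algebraic monodromy. This paper proves that the two categories are equivalent all the same. Part I turns the problem into a question about irreducible local systems on punctured lines and constructs the symmetries needed to study it. Part II answers that question and then adds parameters.

Our starting point is the work of Hai, dos Santos and Tam \cite{HdST}, which treats $\PP^1\sm\{0,\infty\}$, first over $C$ (see also \cite[VI.1.2.6]{Sa72}) and then over a complete local $C$-algebra. Their equivalence depends on an abstract isomorphism $C/\ZZ\simeq C^\times$, found by counting dimensions over $\QQ$, so nothing canonical is to be expected. Few other cases are in the literature. Deligne compared the unipotent objects \cite[\S10]{De89}, and the case of an elliptic curve follows from \cite{BHT}. Recently Bell and Wibmer \cite{BW}, using the specialization theorem of \cite{FW}, settled punctured lines over countable fields. They conjecture that countability is superfluous, and they ask in their introduction whether the same holds for every smooth variety. As they point out, neither category is compatible with extension of $C$, so there is no obvious reduction to $\CC$.

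We answer their question in a functorial form. Let $k$ be a countable algebraically closed subfield of $C$, embedded in $\CC$; every $C$-variety comes from such a subfield. Theorem \ref{main} provides tensor equivalences
\[\tag{$*$}
\begin{array}{c}\text{regular-singular}\\ \text{connections on $X_C$}\end{array}
\arou\sim
\begin{array}{c}\text{$C$-representations}\\ \text{of $\pi_1(X(\CC))$}\end{array}
\]
for {\it all} smooth connected $k$-varieties $X$ {\it simultaneously}. They commute with inverse images along all $k$-morphisms, preserve the dimensions of cohomology groups, and convert exponents into eigenvalues of local monodromy through a single isomorphism $C/\ZZ\simeq C^\times$. The proof is transcendental and does not give the equivalences explicitly. The hard case is that of a field of finite transcendence degree, such as $\ov\QQ$.

Here is how the sections are arranged. Section \ref{s.structures} assembles all connections on all varieties into one first-order structure, and does the same for local systems. Deligne's theorem implies that the two structures have the same theory. This is enough to obtain $(*)$ when $C$ is uncountable.

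Section \ref{s.reduction} shows that each structure is determined by its irreducible objects on punctured lines having semisimple local monodromy. The dimension count of \cite{HdST} is then replaced by a back-and-forth argument (Corollary \ref{criterion}). To run it, one must show that a definable family of such objects has a $k$-point outside its definable subfamilies of smaller dimension. There are countably many of these, and they may be dense: think of the torsion cosets in a torus.

Section \ref{s.twistor} uses mixed twistor structures to produce automorphisms $\Psi_\la$ of the whole structure over $\CC$ (Theorem \ref{symmetry}).

Part II opens with Section \ref{s.moduli}, which deals with a difficulty absent from the proper case: scaling the Higgs field moves the local eigenvalues unless these have absolute value one. We continue the $\Psi_\la$ to imaginary $\la$ and thereby transport every definable family to that unitary case (Proposition \ref{transport}).

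There, definable families are hyperk\"ahler and invariant under a circle. Section \ref{s.leaves} proves that a submanifold with these two properties which passes through a general point has its normal space spanned by {\it parallel} vector fields (Proposition \ref{parallel}). Such a submanifold is therefore detected by first homology. Section \ref{s.points} avoids all of them at once by means of the Albanese variety and Hilbert's irreducibility theorem. The equivalence $(*)$ and its consequences follow in Section \ref{s.conclusions}.

Section \ref{s.parameters} takes a complete local noetherian $C$-algebra $R$ with residue field $C$ and deduces the equivalence
\[\tag{$**$}
\begin{array}{c}\text{regular-singular}\\ \text{connections on $X_R$}\end{array}
\arou\sim
\begin{array}{c}\text{$R$-representations}\\ \text{of $\pi_1(X(\CC))$.}\end{array}
\]
This was known for $\PP^1\sm\{0,\infty\}$ \cite{HdST} and for $C=\CC$ \cite{HdS}.

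Several ideas used below are due to others. Subsets of moduli spaces which are algebraic on both sides of the correspondence were introduced by Simpson \cite{Si93}, and are studied on open varieties in \cite{BuW} and \cite{BBT}. The rigidity of subvarieties which are analytic for all complex structures of a hyperk\"ahler manifold goes back to Verbitsky \cite{Vb}. The $\Psi_\la$ are modelled on Simpson's action of $\CC^\times$ on the pro-algebraic fundamental group \cite{Si92}; see also \cite{Pr}, and \cite{DE} for the use of universal extensions.

\subsection*{Notation and conventions}
\begin{enumerate}[(1)]
\item We fix a countable algebraically closed subfield $k\subset\CC$. The letter $C$ denotes an algebraically closed field containing $k$.
\item The letter $X$ denotes a smooth, connected, locally closed subvariety of some $\PP^N_k$. A {\it punctured line} is the complement of a non-empty finite set in $\PP^1_k$.
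\item $\mcrs(X_C/C)$ is the category of regular-singular integrable connections on $X_C$, and $\loc(X,C)$ that of local systems of finite dimensional $C$-spaces on $X(\CC)$.
\item Dimensions of varieties and manifolds are complex dimensions. Closures and density refer to the classical topology unless we say otherwise. ``Very general'' means outside a meagre set.
\item $\g H=\{\la\in\CC\,:\,\mm{Re}\,\la>0\}$.
\item For model theory we refer to \cite{TZ}. We use the uniqueness of saturated models and, for $\omega$-stable theories, the existence of prime models over any set and the uniqueness of non-forking extensions of types over models. Imaginary elements are allowed throughout.
\end{enumerate}

\section*{\large{\bf Part I}}

\section{Connections and local systems as first-order structures}\label{s.structures}

\begin{dfn}
A local system on a punctured line is {\it basic} if it is irreducible and its local monodromies are semisimple. A regular-singular connection on a punctured line is {\it basic} if it is irreducible and its formal completion at each puncture is a direct sum of connections of rank one.
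\end{dfn}

Given a finite non-empty set $\Sigma\subset X(k)$, a {\it framing} of a connection or of a local system is a basis of its fibre at each point of $\Sigma$.

\begin{dfn}\label{structure}
The structure $\g D(C)$ has one sort for the field $C$ and, for each triple $(X,\Sigma,n)$, one sort for the isomorphism classes of framed objects of rank $n$ in $\mcrs(X_C/C)$. The structure $\g B(C)$ is defined in the same way from $\loc(X,C)$.

The sort attached to $(\mathbb G_m,\{1\},1)$ is denoted by $\XX$. It is $C/\ZZ$ in the first structure and $C^\times$ in the second. We regard exponents modulo $\ZZ$ and eigenvalues of local monodromy as elements of $\XX$, and call both {\it local eigenvalues}. The language consists of:
\begin{enumerate}[(R1)]
\item the ring operations, and a constant for each element of $k$;
\item the relations ``the matrices $(A_x)_{x\in\Sigma}$ describe an arrow $E\to E'$'';
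\item tensor products, and inverse images along the $k$-morphisms $f:X\to X'$ such that $f(\Sigma)\subset\Sigma'$;
\item the relations ``$\dim H^i(X,E)=j$'';
\item for a point $s$ at infinity of a curve, the relation ``the local eigenvalues of $E$ at $s$ are $t_1,\ldots,t_n$'' and, on a punctured line, the relation ``$E$ is basic''.
\end{enumerate}
\end{dfn}

\begin{lem}\label{dictionary}
An isomorphism $\g D(C)\to\g B(C)$ which is the identity on $C$ induces $C$-linear tensor equivalences $\mcrs(X_C/C)\to\loc(X,C)$ commuting with inverse images.
\end{lem}
\begin{proof}
Given $E$, choose a basis in every fibre $E_x$, $x\in X(k)$. For each $\Sigma$ the isomorphism produces a framed local system. These are compatible as $\Sigma$ grows, because forgetting part of a framing is an inverse image along the identity. We obtain a representation, on the spaces $E_x$, of the fundamental groupoid of $X(\CC)$ based at $X(k)$. By (R2), a family of linear maps $E_x\to E'_x$ comes from an arrow of connections if and only if it is an arrow of representations. So the construction is independent of the bases and fully faithful. It is essentially surjective, and (R3) gives the compatibilities.
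\end{proof}

The sorts of $\g B(C)$ are the $C$-points of representation varieties, and its relations are constructible. Hence all its definable sets are constructible, its theory is $\omega$-stable, $\g B(k)\prec\g B(C)$, and $\g B(C)$ is saturated when $C$ is uncountable. By \cite[II.5.9, II.6.2]{De70} we may identify $\g D(\CC)$ with $\g B(\CC)$. We call this structure $\g U$, and ``definable'' refers to it.

An extension of algebraically closed fields gives an embedding of the structures $\g D$. The group $\mm{Aut}(\CC/k)$ acts on $\g U$ by automorphisms in two different ways: on connections, and on the coefficients of local systems.

\begin{lem}\label{elementary}
Let $C_0\subset C_1,C_2\subset\CC$ be countable algebraically closed fields containing $k$, with $C_1$ and $C_2$ algebraically independent over $C_0$. If a set $D$ definable over $\g D(C_1)$ has a point in $\g D(C_2)$, then it has a point in $\g D(C_0)$.
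\end{lem}
\begin{proof}
Spread out logarithmic models of the given point to a family over a smooth connected $C_0$-variety $S$, so that the point is the fibre at some $s\in S(C_2)$ generic over $C_0$. Then $s$ is generic over $C_1$. The points of $S(\CC)$ generic over $C_1$ are conjugate under $\mm{Aut}(\CC/C_1)$, so their fibres all lie in $D$. Monodromy is holomorphic on $S(\CC)$ and $D$ is constructible, so the inverse image of $D$ is a Boolean combination of closed analytic sets. As it is not meagre, it contains a non-empty open set, and hence meets $S(C_0)$.
\end{proof}

Taking $C_1=C_0$ and applying the Tarski--Vaught test, we get $\g D(C_0)\prec\g U$. By directed unions, $\g D(C)\prec\g D(C')$ whenever $C\subset C'$, and all these structures have the theory of $\g U$.

\begin{prp}\label{uncountable}
If $C$ is uncountable, there is an isomorphism $\g D(C)\simeq\g B(C)$ which is the identity on $C$.
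\end{prp}
\begin{proof}
We show that $\g D(C)$ is saturated. Let $p$ be a type over $\g D(C_1)$, where $C_1\subset C$ has smaller cardinality than $C$. There is a countable $C_0\subset C_1$ such that $p$ does not fork over $\g D(C_0)$. Since $\g U$ is saturated, the restriction of $p$ to $\g D(C_0)$ is realized in $\g D(C_2)$ for some countable extension $C_2$ of $C_0$. Embed $C_2$ in $C$, independently from $C_1$ over $C_0$. By Lemma \ref{elementary}, applied to the countable subfields of $C_1$, the type of the realization over $\g D(C_1)$ is finitely satisfiable in $\g D(C_0)$. It is therefore the non-forking extension, namely $p$.

Thus $\g D(C)\simeq\g B(C)$. The automorphism of $C/k$ induced on the field sort can be undone by its action on $\g B(C)$.
\end{proof}

It remains to compare the two elementary substructures $\g D(k)$ and $\g B(k)$ of $\g U$.

\section{Reduction to punctured lines}\label{s.reduction}

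Let $\g M\prec\g U$. We say that a complex local system {\it lies in} $\g M$ if one of its framings is an element of $\g M$; by elementarity, the choice of $\Sigma$ does not matter. Let $\g M^\flat$ be the set of isomorphism classes of basic local systems lying in $\g M$. These classes are imaginary elements, and they include $\XX(\g M)$. We shall often use the following principle: if a set definable over $\g M$ consists of finitely many isomorphism classes, then each of them lies in $\g M$.

\begin{prp}\label{minimal}
Let $\g N\prec\g M\prec\g U$, and suppose that the field sort of $\g M$ is $k$. If $\g N^\flat=\g M^\flat$, then $\g N=\g M$.
\end{prp}
\begin{proof}
Two framings in $\g M$ of the same local system differ by matrices over $k$. So it suffices to show that every $L$ lying in $\g M$ lies in $\g N$.

{\it Step 1: $L$ is irreducible on a punctured line $U$.} We use induction on $\nu(L)$, the sum of the ranks of the nilpotent parts of the local monodromies. The case $\nu(L)=0$ is the hypothesis, so let $\nu(L)>0$. We may shrink $U$, change the coordinate $u$, and twist by $(u-s)^*\chi$ with $\chi\in\XX(\g M)=\XX(\g N)$. In this way we arrange that $U\subset\mathbb A^1$, that the monodromy at $\infty$ is a scalar other than $1$, and that some finite puncture has a Jordan block of size at least two with eigenvalue $1$.

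Let $\chi\ne1$ be a root of unity such that neither $\chi$ nor $\chi^{-1}$ is a local eigenvalue of $L$. Being algebraic over the empty set, $\chi$ lies in $\g N$. Let $L'=\mm{MC}_\chi(L)$ be the middle convolution \cite[2.8--2.9]{Ka}. It is irreducible and $\mm{MC}_{\chi^{-1}}(L')\simeq L$. By \cite[3.3.6]{Ka} and our choices, each Jordan block with eigenvalue $1$ at a finite puncture loses one in size, the other blocks keep their size, and all new blocks have size one. Hence $\nu(L')<\nu(L)$.

On $\{(u,v)\in U^2:u\neq v\}$ put $\cc E=u^*L\ot(v-u)^*\chi$. Then $L'\subset R^1v_*\cc E$. As $v_*\cc E=0$, we have
\[
\mm{Ext}^1(v^*N,\cc E)=\mm{Hom}(N,R^1v_*\cc E)
\]
for each local system $N$ on $U$. So $L'$ is one of the finitely many irreducible $N$ for which this Ext group is non-zero. It follows that $L'$ lies in $\g M$, hence in $\g N$ by induction. The same argument, applied to $L'$ and $\chi^{-1}$, shows that $L$ lies in $\g N$.

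{\it Step 2: $L$ is irreducible on any $X$.} We may assume $\dim X>0$. By the Lefschetz theorem there is a morphism $g:Z\to X$ from a smooth connected curve which is surjective on fundamental groups. After shrinking $Z$, there is a finite \'etale morphism $f:Z\to U$ to a punctured line. Consider the relation $\mm{Hom}(g^*L,f^*N)\ne0$ between irreducible local systems $L$ on $X$ and $N$ on $U$. Each $L$ is related to a finite non-empty set of classes $N$, and each $N$ to finitely many classes $L$. We conclude by Step 1.

{\it Step 3: $L$ is reducible.} Take $\Sigma$ to be one point. Then $L$ has a block triangular framing $\rho\in\g M$. By induction on the rank, its diagonal blocks $\rho_1,\rho_2$ belong to $\g N$. The block triangular representations with these diagonal blocks form the finite dimensional space of cocycles $Z^1(\pi_1,\mm{Hom}(\rho_2,\rho_1))$. This set and its linear structure, given by the Baer sum, are definable over $\rho_1,\rho_2$ by (R2). So $\g N$ contains a basis. The coordinates of $\rho$ in this basis belong to the field sort $k$ of $\g M$, whence $\rho\in\g N$.
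\end{proof}

\begin{dfn}
A structure $\g M\prec\g U$ is {\it rich} if, for every finite tuple $a$ in $\g M^\flat$ and every $y\in\g U^\flat$, the type of $y$ over $a$ is realized in $\g M$.
\end{dfn}

\begin{cor}\label{criterion}
If $\g D(k)$ and $\g B(k)$ are rich, then they are isomorphic.
\end{cor}
\begin{proof}
Both are countable, so a back-and-forth construction gives an elementary bijection $\g D(k)^\flat\to\g B(k)^\flat$. The prime model over $\g D(k)^\flat$ embeds in $\g D(k)$, and equals it by Proposition \ref{minimal}. The bijection therefore extends to an elementary embedding $\g D(k)\to\g B(k)$. This is onto by Proposition \ref{minimal} again.
\end{proof}

\section{Twistor symmetries}\label{s.twistor}

\subsection{Harmonic bundles}\label{ss.harmonic}
We recall the results of \cite{Si90}, \cite{Mo07} and \cite{Mo09}. A semisimple local system $L$ on $X(\CC)$ carries a tame and purely imaginary pluriharmonic metric, unique up to automorphisms of $L$. Write its connection as $D+\theta+\theta^*$, where $D$ is unitary and $\theta$ is the Higgs field. For $\la\in\CC^\times$, the connection
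\[
D+\la^{-1}\theta+\la\theta^*
\]
is flat. It defines a local system $L_\la$, which is filtered at infinity by the growth of its sections. For $t\in\CC^\times$ put
\[
t_\la=\frac t{|t|}\,|t|^{(\la+\la^{-1})/2}.
\]
A Jordan block with eigenvalue $t$ in a local monodromy of $L$ gives a Jordan block of the same size, with eigenvalue $t_\la$, in the graded piece of weight $c(\la)\log|t|$ of $L_\la$. Here $c(\la)$ is a real number which vanishes exactly when $\la$ is real. Note that $t\mapsto t_\la$ is an automorphism of $\CC^\times$ for $\la\notin i\RR$, while $|t_\la|=1$ for $\la\in i\RR$.

For each $\la$, the Kobayashi--Hitchin correspondence \cite{Mo09} identifies tame harmonic bundles with polystable filtered local systems whose characteristic numbers vanish. The local invariants on either side determine those on the other.

\subsection{Mixed twistor structures}
Let $\bb V(X)$ be the category of admissible, graded-polarizable variations of mixed twistor structure on $X(\CC)$ whose graded pieces are tame and purely imaginary; see \cite{Mo15} and \cite[\S4.2]{BBT}. These are the smooth objects among the regular mixed twistor $\cc D$-modules with KMS-spectrum in $\RR\times i\RR$. An object $V$ has an underlying local system $V_\la$ for each $\la\in\CC^\times$. The pure objects of weight zero are the families $(L_\la)$ above. The objects coming from $\bb V(\mm{pt})$, the category of mixed twistor structures, are called {\it constant}.

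\begin{thm}[Simpson, Sabbah, Mochizuki]\label{mtm}
Let $\la\in\g H$.
\begin{enumerate}[(1)]
\item The categories $\bb V(X)$ are Tannakian and stable under inverse images. The functor $V\mapsto V_\la$ is an exact faithful tensor functor commuting with inverse images.
\item Every irreducible local system is of the form $V_\la$, with $V$ pure of weight zero.
\item There is a $\delta$-functor $\bb H^i:\bb V(X)\to\bb V(\mm{pt})$, commuting with tensor products by constant objects, such that $\bb H^i(V)_\la=H^i(X(\CC),V_\la)$. Moreover $\bb H^0(V)$ is a constant subobject of $V$.
\item For each $V$ there is an extension $0\to V\to E\to\bb H^1(V)\to0$ in $\bb V(X)$ whose connecting map is the identity of $\bb H^1(V)$.
\end{enumerate}
\end{thm}
\begin{proof}
This is the formalism of \cite{Mo15}, which builds on \cite{Sab} and \cite{Mo07}. If $a:X\to\mm{pt}$, the $\bb H^i(V)$ are the cohomology objects of $a_*V$. Mixed twistor structures have cohomological dimension one, so $a_*V$ is the sum of its shifted cohomology objects, and (4) follows by adjunction. The theory is usually stated for $\la=1$, so we explain the two places where the value of $\la$ matters.

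For (2), filter an irreducible local system $L$ by giving each local eigenvalue $t$ the weight $c\log|t|$, where $c\in\RR$. The characteristic numbers are forms of degrees one and two in the weights, whose coefficients depend only on the multiplicities along the boundary divisors and their crossings \cite[\S6]{Mo09}. For non-real $\mu\in\g H$, the filtered local system $L_\mu$ has these multiplicities and the weights $c(\mu)\log|t|$, with $c(\mu)\ne0$, and its characteristic numbers vanish. Hence they vanish for every $c$. For the appropriate $c$, the Kobayashi--Hitchin correspondence at $\la$ gives a purely imaginary harmonic bundle, as required.

For (3), the $\bb H^i(V)$ are all vector bundles in the variable $\la$, so their formation commutes with restriction to a given $\la$. The restriction is the cohomology of the logarithmic de Rham complex of the lattice with parabolic weights in $(-1,0]$. An element $(p,iq)$ of the KMS-spectrum contributes the eigenvalue $-p+iq(\la+\la^{-1})$ to the residue. For $\la\in\g H$, this is an integer only if $q=0$; in that case $p$ is the parabolic weight, so $p=0$. The complex therefore computes $H^i(X(\CC),V_\la)$ by \cite[II.6.10]{De70}.
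\end{proof}

\begin{thm}\label{symmetry}
For each $\la\in\g H$ there is an automorphism $\Psi_\la$ of $\g U$ which is the identity on $\CC$ and sends the class of each semisimple local system $L$ to that of $L_\la$.
\end{thm}
\begin{proof}
{\it Step 1: Every local system $L$ embeds in some $V_\la$.} We use induction on the length. Let $L'\subset L$ have irreducible quotient, which we write as $W_\la$, and embed $L'$ in $V'_\la$. Then $L$ embeds in an extension of $W_\la$ by $V'_\la$, whose class lies in $H_\la$, where $H=\bb H^1(W^\vee\ot V')$. Take the extension of Theorem \ref{mtm}(4) for $W^\vee\ot V'$, tensor it with $W$, and push it out along the evaluation. We get an extension $V$ of $H\ot W$ by $V'$. Each extension of $W_\la$ by $V'_\la$ is the inverse image in $V_\la$ of some $\eta\ot W_\la$, with $\eta\in H_\la$, or else is split. So $L$ embeds in $V_\la\oplus W_\la$.

{\it Step 2: The Tannakian groups.} Fix $x\in X(k)$. Let $G$ and $G_0$ be the groups of $\bb V(X)$ and $\bb V(\mm{pt})$ for the fibre functors $V\mapsto(V_\la)_x$ and $V\mapsto V_\la$. The map $G\to G_0$ is split by $x$; let $N$ be its kernel. If $\Pi$ is the group of $\loc(X,\CC)$, we have a morphism $\Pi\to N$, which is a closed immersion by Step 1.

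In any algebraic quotient of $G$, the image of $\Pi$ is, by Chevalley's theorem, the stabilizer of a line. This line is a local system $\ell\subset V_\la$ of rank one. Choose $W$ with $W_\la=\ell^{-1}$. By Theorem \ref{mtm}(3), the line $\ell\ot\ell^{-1}$ lies in a constant subobject of $V\ot W$, so $N$ fixes it. Hence $N$ stabilizes $\ell$. We conclude that $\Pi=N$.

{\it Step 3: Comparison of $\la$ with $1$.} Let $\cc A$ be the algebra in $\mm{Ind}\,\bb V(\mm{pt})$ given by the regular representation for the fibre functor at $1$. Then $\mm{Spec}\,\cc A_\la$ is a $G_0$-torsor. It has a point $\epsilon:\cc A_\la\to\CC$ \cite{Wi}, which we choose independently of $X$. Let $\bb M(X)$ be the category of $\cc A$-modules in $\mm{Ind}\,\bb V(X)$, and define
\[
r_\la:\bb M(X)\aro\mm{Ind}\,\loc(X,\CC),\qquad M\longmapsto M_\la\ot_{\cc A_\la,\epsilon}\CC.
\]
The category $\bb M(X)$ is that of $G$-equivariant quasi-coherent sheaves on $G/N$, and $r_\la$ takes the fibre at the origin. By Step 2 it is a tensor equivalence. It commutes with inverse images, and $\bb M(X)$ does not depend on $\la$.

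Put $\Psi_\la=r_\la r_1^{-1}$. This is a system of $\CC$-linear tensor autoequivalences of the categories $\loc(X,\CC)$, commuting with inverse images and in particular with fibres. So it acts on framed objects and respects (R1)--(R3). Taking $M=\cc A\ot V$ gives $\Psi_\la(V_1)=V_\la$. Local eigenvalues depend only on the semisimplification, so (R5) is respected by Section \ref{ss.harmonic}. Finally, $\bb H^i(M)$ belongs to $\bb M(\mm{pt})$, so it equals $\cc A\ot H^i$ for a vector space $H^i$. The stalks and the cohomology groups of $M_\la$ are thus free over $\cc A_\la$. It follows that $H^i(X(\CC),r_\la M)=H^i$ for every $\la\in\g H$, which gives (R4).
\end{proof}

\begin{cor}\label{kummer}
Let $\g M$ be $\g D(k)$ or $\g B(k)$, and let $a$ be a finite tuple in $\g M^\flat$. The type over $a$ of any finite tuple in $\XX(\g U)$ is realized in $\g M$.
\end{cor}
\begin{proof}
It is enough to treat one element at a time. Definable subsets of $\XX(\g U)=\CC^\times$ are constructible, so $\XX$ is strongly minimal. Algebraic types are realized in $\g M$. The elements of $\XX$ algebraic over $a$ form a set of finite dimension, since $a$ has finite Morley rank. So it suffices to find arbitrarily long independent tuples in $\XX(\g M)$.

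If the numbers $\log|t_1|,\ldots,\log|t_m|$ are linearly independent over $\QQ$, the points $\Psi_\la(t_1,\ldots,t_m)$ are Zariski dense in $(\CC^\times)^m$. Every set definable without parameters and containing $(t_1,\ldots,t_m)$ is then Zariski dense, so the $t_j$ are independent. In $\g B(k)$ we take the primes $2,3,5,\ldots$, and in $\g D(k)$ the exponents $i\sqrt2,i\sqrt3,i\sqrt5,\ldots$
\end{proof}

\section*{\large{\bf Part II}}

We now set out to prove that $\g D(k)$ and $\g B(k)$ are rich.

\section{Moduli of basic local systems}\label{s.moduli}

A {\it datum} $t$ consists of a punctured line, a rank $n$, and numbers $t_{s,1},\ldots,t_{s,n}\in\CC^\times$ for each puncture $s$. Let $\ov M_t$ be the affine variety of semisimple local systems whose monodromy at each $s$ is conjugate to $\mm{diag}(t_{s,1},\ldots,t_{s,n})$. Let $M_t\subset\ov M_t$ be the smooth open subset of the irreducible ones. A finite list of data is again called a datum, and its spaces $M_t$ and $\ov M_t$ are the corresponding products. We call $t$ {\it unitary} if its entries have absolute value one; then $t_\la=t$.

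\subsection{The hyperk\"ahler structure}
Write $\psi_\la(y)=y_\la$. The Hitchin map $h$ has as components the coordinates of the differentials $\mm{tr}(\theta^d)$, and such a coordinate is said to have weight $d$. We shall use the following known facts.

\begin{enumerate}[(H1)]
\item The $L^2$-metric makes $M_t$ a hyperk\"ahler manifold, and $\psi_\la$ is holomorphic for the member $I_\la$ of its twistor family of complex structures. The point $y_\la$ depends continuously on $(y,\la)$ and holomorphically on $\la$. See \cite{Ko}, \cite{BB}.

\item Let $t$ be unitary. Then $\ov M_t$ is homeomorphic to the quasi-projective moduli space of polystable strongly parabolic Higgs bundles with the corresponding weights, whose complex structure extends $I_0$, and the $\psi_\la$ are continuous on $\ov M_t$. The map $h:\ov M_t\to\CC^N$ is proper. The action $\theta\mapsto s\theta$ of $\CC^\times$ multiplies the holomorphic symplectic form by $s$. For $|s|=1$ it is isometric and equals $\psi_{1/s}$. The set $M_t\cap h^{-1}(0)$ is isotropic. See \cite{Si90}, \cite{Ko}, \cite{Yo}, \cite{BKV}.

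\item Let $t$ be unitary and $y\in M_t$. If $h_j$ has weight $d$, the norm of $dh_j$ at $s\cdot y$ is $O(s^{d-1})$ as $s\to+\infty$.
\end{enumerate}

Continuity at reducible points in (H2) is proved as in \cite[\S7]{Si94}. Harmonic bundles on which $h$ is bounded subconverge on compact sets, and the curvature estimate of \cite[\S2]{Si90}, which is uniform for them, makes the sections of their parabolic extensions converge as well. Conversely, $h$ is locally bounded on $\ov M_t$, because the harmonic metric has no more energy than a metric which is flat near the punctures.

Fact (H3) follows from the formula $d\cdot\mm{tr}(\theta^{d-1}\dot\theta)$ for the derivative of $\mm{tr}(\theta^d)$. This derivative lies in a finite dimensional space, so it may be measured on a fixed disc away from the punctures. On that disc, the Higgs field of $s\cdot y$ has norm $O(s)$ by Simpson's estimate \cite[Proposition 2.1]{Mo16}.

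\begin{lem}\label{diffeo}
For $\la$ outside a closed discrete subset of $\CC^\times$ contained in $i\RR$, the map $\psi_\la$ is a diffeomorphism $M_t\to M_{t_\la}$.
\end{lem}
\begin{proof}
Exclude the $\la$ for which $\chi\mapsto\chi_\la$ fails to be injective on the finite set of products of subfamilies of entries of $t$, the empty product included. For the other $\la$, the filtrations of Section \ref{ss.harmonic} are determined by the eigenspaces. The local eigenvalues of any sub-local system have product $1$, so its weights have sum zero. Stability is therefore the same as irreducibility, and $\psi_\la$ is bijective by the Kobayashi--Hitchin correspondence. By (H1) it is a holomorphic bijection between complex manifolds.
\end{proof}

\subsection{Special sets}
\begin{dfn}
The {\it special} subsets of $M_t$ form the smallest Boolean algebra which contains the subsets definable over $t$, the closure of each of its members, and the singular locus and irreducible components of each of its closed members. A {\it special manifold} is a special set which is a smooth, connected, locally closed subvariety.
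\end{dfn}

Every special set is a finite union of special manifolds. The operations in the definition commute with any diffeomorphism which matches the constructible sets involved. Indeed, the singular points of a complex variety are those where it is not a smooth submanifold \cite[\S2]{Mi}, and its irreducible components are the closures of the connected components of its smooth locus.

\begin{prp}\label{transport}
\begin{enumerate}[(1)]
\item If $t$ is unitary, every special subset of $M_t$ is mapped onto itself by $\psi_\la$ for all $\la\in\g H$.
\item For any $t$, there is $\mu\in i\RR$ such that $\psi_\mu:M_t\to M_{t_\mu}$ is a diffeomorphism sending special sets to special sets. The datum $t_\mu$ is unitary.
\end{enumerate}
\end{prp}
\begin{proof}
A subset of $M_t$ definable over $t$ is the fibre $D_t$ of a family $D_{t'}\subset M_{t'}$ definable without parameters. By Theorem \ref{symmetry},
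\begin{equation}\label{e.transport}
\psi_\la(D_t)=D_{t_\la}\qquad(\la\in\g H).
\end{equation}
This proves (1), irreducible components being preserved because $\g H$ is connected and $\psi_1=\mm{id}$.

For (2), let $T$ be the Zariski closure of the curve $\la\mapsto t_\la$. Over a dense Zariski open subset of $T$, the pairs $(M_{t'},D_{t'})$ form a topologically locally trivial family \cite{Ve}. There are countably many $D$, and each excludes a discrete set of values of $\la$. So we can choose $\mu\in i\RR$ which is allowed by Lemma \ref{diffeo} and such that $t_\mu$ lies in all these open sets.

Fix $D$ and trivialize over a small disc $\Delta$ around $\mu$. The $\psi_\la$ give a continuous bijection $M_t\times\Delta\to M_{t_\mu}\times\Delta$ over $\Delta$, which is a homeomorphism by invariance of domain. By \eqref{e.transport}, for $\la\in\Delta\cap\g H$ it matches the closed sets
\[
\ov{D_t},\quad\ov{\ov{D_t}\sm D_t},\quad\ldots
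\]
with the corresponding sets for $D_{t_\mu}$. By continuity of the map and of its inverse, the same is true at $\la=\mu$. As $D_t$ is a Boolean combination of finitely many of these closed sets, $\psi_\mu(D_t)=D_{t_\mu}$.
\end{proof}

\section{Hyperk\"ahler submanifolds invariant under the circle}\label{s.leaves}

In this section $t$ is unitary. We write $g$ for the metric, $I=I_0$, $J$ and $K=IJ$ for the complex structures, $\omega$ for the K\"ahler form of $I$, and $\Omega=g(J\cdot,\cdot)+ig(K\cdot,\cdot)$. ``Holomorphic'' and ``analytic'' refer to $I$, whereas ``algebraic subset of $\ov M_t$'' refers to the variety of local systems. Let $\xi$ be the Killing field generating the circle action. We have $\cc L_\xi\Omega=i\Omega$, and so $\cc L_\xi J=-K$. The metric is real-analytic, being K\"ahler and Ricci-flat.

For a vector field $v$ put $Z_v=\Omega(\xi,v)$. If $v$ preserves $\xi$ and $\Omega$, Cartan's formula gives
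\begin{equation}\label{e.period}
dZ_v=-i\,\Omega(v,\cdot).
\end{equation}

\subsection{Leaves and the Hitchin map}
\begin{dfn}
A {\it leaf} is a connected submanifold, not necessarily closed, whose tangent spaces contain $\xi$ and are stable under $I$ and $J$. An {\it invariant manifold} is a smooth, connected, locally closed algebraic subset $Y\subset M_t$ such that $\psi_\la(Y)=Y$ for all $\la\in\g H$.
\end{dfn}

An invariant manifold is complex for all $I_\la$ with $\la\in\g H$ and is tangent to $\xi$, so it is a leaf. A leaf is totally geodesic, because its second fundamental form is bilinear for the two anticommuting structures $I$ and $J$.

\begin{lem}\label{poisson}
On a leaf $\Lambda$, the components of $h$ commute for the Poisson bracket of $\Omega|_\Lambda$.
\end{lem}
\begin{proof}
Let $y\in\Lambda$, and let $h_i,h_j$ have weights $d,e$. The tangent space of $s\cdot\Lambda$ at $s\cdot y$ is stable under $J$ for $s$ near $1$, hence for all $s>0$ by real-analyticity. On a quaternionic subspace, the bracket is bounded by a fixed multiple of the product of the norms of the differentials. By homogeneity and (H3),
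\[
s^{d+e-1}\,|\{h_i,h_j\}_\Lambda(y)|=|\{h_i,h_j\}_{s\cdot\Lambda}(s\cdot y)|=O(s^{d+e-2}).
\]
Let $s\to\infty$.
\end{proof}

\begin{prp}\label{fibration}
Let $Y$ be an invariant manifold of dimension $2n$, with closure $\ov Y$ in $\ov M_t$. Then $B=h(\ov Y)$ is an irreducible algebraic cone of dimension $n$, and $Y\cap h^{-1}(0)$ is non-empty of dimension $n$. Over a dense Zariski open cone $B^\circ\subset B$, the map $h|_Y$ is a proper submersion whose fibres are unions of Lagrangian abelian varieties.
\end{prp}
\begin{proof}
We first establish a statement about closed sets.

{\it Claim.} Let $Q\subset\ov M_t$ be a closed algebraic set of dimension $q$ such that $\psi_\la(Q)\subset Q$ for all $\la\in\g H$. Then $Q$ is analytic, and both $h(Q)$ and $Q\cap h^{-1}(0)$ have dimension at most $q/2$.

We use induction on $q$, for all unitary data at once. Each holomorphic curve $\la\mapsto y_\la$ in $Q$ stays in one irreducible component. So the components inherit the hypothesis, and we may assume that $Q$ is irreducible.

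Splitting $t$ into data of smaller rank gives finitely many direct sum maps $\ov M_{t'}\to\ov M_t$, the identity included. They are algebraic, holomorphic and finite, they are compatible with $\psi_\la$ and $h$, and the images of the $M_{t'}$ cover $\ov M_t$. Replacing $Q$ by a component of one of its inverse images, we may assume that $Q$ meets $M_t$.

A proper closed subset of an irreducible variety has no compactly supported cohomology in the top degree, so it is not homeomorphic to the variety. Hence the diffeomorphism $\psi_\la$ maps $Q\cap M_t$ {\it onto} itself. The smooth locus $Q'$ of $Q\cap M_t$ is thus a leaf, and the induction hypothesis applies to $Q\sm Q'$. By the Remmert--Stein theorem, $Q$ is analytic. On $Q'$, the rank of $h$ is at most $q/2$ by Lemma \ref{poisson}, and $h^{-1}(0)$ is isotropic by (H2). This proves the Claim.

The Claim applies to $\ov Y$ and to $\partial Y=\ov Y\sm Y$. Being analytic and stable under the circle, these sets are stable under $\CC^\times$. Since $h$ is proper, $B$ and $h(\partial Y)$ are closed analytic cones for positive weights, hence algebraic, and $0\in B$. The two bounds in the Claim force $B$ and $\ov Y\cap h^{-1}(0)$ to have dimension exactly $n$. The corresponding sets for $\partial Y$ have smaller dimension. So $Y$ meets $h^{-1}(0)$ in dimension $n$.

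Remove from $B$ its singular locus, the set $h(\partial Y)$, and the image of the locus where $\ov Y\to B$ is not smooth. Over the remaining open cone, the fibres are projective manifolds of dimension $n$. They are Lagrangian by Lemma \ref{poisson}, and their components are tori by Liouville's theorem on integrable systems.
\end{proof}

\subsection{Leaves through a very general point}
\begin{prp}\label{parallel}
Let $Y$ be an invariant manifold. There exist a finite connected covering $\wt Y\to Y$ and an $I$-stable space $\g f$ of parallel vector fields on $\wt Y$, commuting with $\xi$, with the following property. If $y\in\wt Y$ is very general, the normal space at $y$ of any leaf $\Lambda\subset\wt Y$ through $y$ is contained in $\g f\oplus J\g f$.
\end{prp}
\begin{proof}
We may assume $\dim Y=2n>0$. Let $Y^\circ\to S\to B^\circ$ be the Stein factorization of the submersion in Proposition \ref{fibration}, and let $A_b$ be the fibre over $b\in S$. The spaces $H_1(A_b,\RR)=\mm{Lie}\,A_b$ form a polarizable variation of Hodge structure $\VV$ on $S$, with a lattice. Its local flat sections act on $Y^\circ$ as holomorphic vector fields of translation. They preserve $\Omega$, as in any Lagrangian torus fibration. They preserve $\xi$, because the circle maps fibres biholomorphically to fibres. Since the fibres are Lagrangian, $T_yY=\mm{Lie}\,A_b\oplus J\,\mm{Lie}\,A_b$.

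{\it Step 1: Leaves are linear along the fibres.} Let $\Lambda$ be a leaf through $y\in A=A_b$, and let $p$ be the orthogonal projection of $TY|_\Lambda$ onto $T\Lambda$. It is parallel and commutes with $I$ and $J$; in particular it is holomorphic. It sends the Hamiltonian field of $h_j|_Y$ to that of $h_j|_\Lambda$, which is tangent to the fibres by Lemma \ref{poisson}. So $p$ preserves $\mm{Lie}\,A$ along $\Lambda\cap A$. Let $\g u$ and $\g u'$ be the image and the kernel of $p_y$ in $\mm{Lie}\,A$. These are complex subspaces, and the normal space of $\Lambda$ at $y$ is $\g u'\oplus J\g u'$.

By real-analyticity and the compactness of $A$, every germ of leaf at a point of $A$ extends to a leaf which is a geodesic ball of a fixed radius. For $v\in\g u$, the field $p(v)$ is bounded independently of the leaf. Its complex orbit through $y$ can therefore be continued, together with the leaf, to a holomorphic map $\phi:\CC\to A$. Then $z\mapsto p_{\phi(z)}$ is a bounded holomorphic map $\CC\to\mm{End}(\mm{Lie}\,A)$, hence is constant, and $\phi(z)=y+zv$. It follows that $\g u$ and $\g u'$ are orthogonal at every point of the real torus $A'=\ov{y+\g u}$.

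{\it Step 2: If $y$ is very general, then $A'=A$.} Write $\omega|_A=\omega_0+dd^c\varphi$, with $\omega_0$ invariant under translations. For $u\in\g u$ and $u'\in\g u'$, the function $dd^c\varphi(u,u')$ is a sum of derivatives along $u$ and $Iu$, so its mean over $A'$ is zero. Thus $\g u'$ is the orthogonal of $\g u$ for $\omega_0$.

If $A'\ne A$, some non-zero $\gamma\in H^1(A,\ZZ)$ vanishes on $\g u$. Its $\omega_0$-dual $v_\gamma$ lies in $\g u'$, hence is normal to $\Lambda$. As $\xi$ is tangent to $\Lambda$, we get $Z_{v_\gamma}(y)=0$. Now $\omega_0$ represents the class of $\omega$, so $v_\gamma$ extends to a flat local section of $\VV$, and there are countably many such sections. By \eqref{e.period}, each $Z_{v_\gamma}$ has a nowhere dense zero set. This proves the assertion.

When $A'=A$, we have $\omega|_A=\omega_1+\omega_2$, where $\omega_1$ and $\omega_2$ involve only the differentials of the coordinates on $\g u$ and $\g u'$ respectively. Since $d\omega=0$, the coefficients of $\omega_1$ are constant along $\g u'$. Those of $\omega_2$ are constant along $\g u$, hence on all of $A$. So {\it the translations by $\g u'$ preserve $\omega|_A$}.

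{\it Step 3: These translations are Killing fields of $Y$.} The translations preserving $\omega|_{A_b}$ form a closed subgroup, whose Lie algebra is therefore spanned by lattice vectors. For a local section of the lattice, belonging to this Lie algebra is a real-analytic condition on $b$. Let $\g k\subset\VV$ be the local system spanned by the lattice sections for which the condition holds identically. For very general $b$, the Lie algebra is $\g k_b$. By Step 2,
\begin{equation}\label{e.inside}
\g u'\subset\g k_b\cap I\g k_b\qquad\text{if $y$ is very general.}
\end{equation}

Let $v$ be a lattice section of $\g k$, and put $\beta=\cc L_v\omega$. This is a closed real $(1,1)$-form vanishing on the fibres. If $w$ is a vector of type $(0,1)$ at $b$, the function $\beta(v,\wt w)$ on $A_b$ does not depend on the local lift $\wt w$ of $w$. The equation $\ov\partial\beta=0$ shows that it is holomorphic, so it is constant. Hence $\beta(v,\cdot)$ comes from the base, and so does its differential $\cc L_v\beta$. Thus $\cc L_v^3\omega=0$, which means that $\omega$ varies polynomially under the flow of $v$. This flow is periodic, so $\cc L_v\omega=0$. Therefore all sections of $\g k$ are Killing fields.

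{\it Step 4: The monodromy of $\g k$ is finite.} By Proposition \ref{fibration}, there is a point $y_0\in Y\cap h^{-1}(0)$. Choose a ball $\Delta\subset Y$ around $y_0$ and an $n$-dimensional complex submanifold $\Sigma\subset\Delta$ meeting $h^{-1}(0)$ only at $y_0$. After shrinking $\Sigma$, the map $h$ is finite from $\Sigma$ to the intersection $B_\varepsilon$ of $B$ with a small ball around $0$. The inclusion $B^\circ\cap B_\varepsilon\subset B^\circ$ is a homotopy equivalence, as $B^\circ$ is a cone. So a connected open subset $\Sigma'\subset\Sigma\cap Y^\circ$ is a finite covering of the complement of a proper analytic subset in $B^\circ\cap B_\varepsilon$. The image of $\pi_1(\Sigma')$ in $\pi_1(S)$ then has finite index.

On a simply connected real-analytic Riemannian manifold, every germ of Killing field extends globally \cite{No}. Applying this to $\Delta$, we see that $\pi_1(\Sigma')$ acts trivially on $\g k$.

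{\it Step 5: Conclusion.} On a finite \'etale covering of $S$, the local system $\g k$ lies in the fixed part of $\VV$, on which $I$ is flat \cite[7.22]{Sc}. So $\g f=\g k\cap I\g k$ is a local system with finite monodromy whose sections are stable under $I$. For such a section $v$, the endomorphism $\nabla v$ commutes with $I$, and both $\nabla v$ and $I\nabla v$ are skew-symmetric. Hence $\nabla v=0$.

These fields continue along all paths in $Y$ by \cite{No}, and $\pi_1(Y^\circ)\to\pi_1(Y)$ is onto. They therefore become global on a finite covering $\wt Y$. The required property is \eqref{e.inside}.
\end{proof}

\subsection{Leaves meeting a given fibre}
Suppose that $M_t=M_{t_0}\times M_{t_1}$, and let $\pi:\wt Y\to M_{t_0}$ be the projection. The bundle $T_\pi=\ker d\pi$ is an intersection of two parallel quaternionic bundles, so it is parallel and quaternionic. In particular $\pi$ has constant rank. The next statement holds for {\it every} fibre of $\pi$, even one which contains no very general point.

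\begin{cor}\label{relative}
Let $F$ be a connected component of a fibre of $\pi$. There is a dense open set $F^*\subset F$ with the following property. If a leaf $\Lambda\subset\wt Y$ meets $F^*$ and $\dim\Lambda<\dim F$, then some non-zero $v\in\g f$ is tangent to $F$ and normal to $\Lambda$.
\end{cor}
\begin{proof}
Put $P=\g f\oplus J\g f$. Let $\cc V$ be the smallest Lie algebra of vector fields containing $\xi$ and stable under $I$ and $J$, and let $\cc V_y\subset T_y\wt Y$ be its set of values at $y$. The fields in $\cc V$ are real-analytic and tangent to every leaf. On the dense open set $O$ where $\dim\cc V_y$ is maximal, they define a foliation by leaves. Proposition \ref{parallel} and continuity give $\cc V_y^\perp\subset P$ for all $y\in O$.

Locally, $\wt Y$ is a product $Y_0\times Y_1$ of hyperk\"ahler manifolds, with $TY_1=T_\pi$. The flow of $\xi$ preserves $T_\pi$ and the metric, so $\xi$ is the sum of a field on $Y_0$ and a field on $Y_1$. The same is then true of every element of $\cc V$. Hence the condition
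\[
\cc V_y^\perp\cap T_\pi\subset P
\]
depends only on the component of $y$ in $Y_1$. As it holds on $O$, it holds on a dense open subset $F^*$ of $F$.

Let $y\in\Lambda\cap F^*$. Since $\dim\Lambda<\dim F$, some non-zero vector of $T_\pi$ at $y$ is normal to $\Lambda$. It is orthogonal to $\cc V_y$, so it is the value of a field $w\in P$. Being parallel, $w$ lies in $T_\pi$ everywhere and is normal to $\Lambda$ along all of $\Lambda$. The fields of $P$ with these two properties form a space stable under $J$ and $[\xi,\cdot]$. Write $w=v_1+Jv_2$, with $v_1,v_2\in\g f$. If $v_2=0$, take $v=w$. Otherwise take $v=J[\xi,w]=-Iv_2$.
\end{proof}

\section{Generic points defined over $k$}\label{s.points}

Let $\g M$ be $\g B(k)$ or $\g D(k)$, and let $t$ be a datum, no longer assumed unitary, with entries in $\XX(\g M)$. Then $M_t$ is the complex manifold attached to a smooth $k$-variety $\cc M_t$ whose $k$-points are the classes lying in $\g M$. For $\g B(k)$, this is the variety of local systems. For $\g D(k)$, choose representatives in $k$ for the entries of $t$, equal classes having equal representatives. Then $\cc M_t$ is the moduli space of irreducible logarithmic connections having semisimple residues with these eigenvalues \cite{Ni}.

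The punctures, the exponents or eigenvalues, and $\cc M_t$ are defined over a finitely generated field $k_0\subset k$. An automorphism of $\CC/k_0$ preserving $k$ acts on coefficients in the first case, and on connections in the second. In both cases it permutes the sorts and relations of Definition \ref{structure}. So it permutes the subsets of $M_t$ definable over $t$.

\begin{lem}\label{constructible}
Subsets of $M_t$ definable over $\g M$, as well as special subsets, are $k$-constructible in $\cc M_t$. The group $\mm{Aut}(k/k_0)$ permutes the special subsets.
\end{lem}
\begin{proof}
Let $D$ be definable over $\g M$. It is constructible in the variety of local systems, and it is stable under the action of $\mm{Aut}(\CC/k)$ on $\cc M_t(\CC)$. The closure of an orbit is the set of complex points of a closed $k$-subvariety. So $D$ is covered by countably many closed $k$-subvarieties contained in $\ov D$. By Baire's theorem, each of the finitely many irreducible components of $\ov D$ is one of them. Repeating the argument with $\ov D\sm D$ proves that $D$ is $k$-constructible. The operations defining special sets preserve $k$-constructibility and commute with conjugation.
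\end{proof}

Suppose again that $M_t=M_{t_0}\times M_{t_1}$, and let $a\in\cc M_{t_0}(k)$.

\begin{prp}\label{point}
Let $Y\subset M_t$ be a special manifold whose fibre $Y_a$ is non-empty. There is $z\in Y_a(k)$ such that every special set containing $z$ has dimension at least $\dim Y_a$.
\end{prp}
\begin{proof}
We may assume $\dim Y_a>0$. Take $\mu$ as in Proposition \ref{transport}, and use $\psi_\mu$ to carry the metric, the complex structures and the field $\xi$ from $M_{t_\mu}$ to $M_t$. This respects the product decomposition, and special manifolds become invariant manifolds. So Section \ref{s.leaves} applies to them.

Let $\wt Y$ and $\g f$ be given by Proposition \ref{parallel}. The covering $\wt Y\to Y$ is algebraic over $k$ by Riemann's existence theorem. Let $F$ be a component of the fibre of $\wt Y$ over $a$, and let $\g f_F\subset\g f$ be the subspace of fields tangent to $F$.

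{\it Step 1: Conjugation preserves first homology.} Let $G$ be the generalized Albanese variety of the $k$-variety $\wt Y$. It is semi-abelian and $H_1(\wt Y,\RR)=H_1(G,\RR)$. For a smooth connected subvariety $W\subset\wt Y$, the image of $H_1(W,\RR)$ is the first homology of the semi-abelian subvariety generated by the differences of points of $W$. A semi-abelian subvariety of $G$ is determined by its maximal torus and its image in the abelian quotient. So they are all defined over one finitely generated field.

Enlarge $k_0$ so that it contains $i$, and so that $Y$, $\wt Y$, $F$, the Albanese map and all these subvarieties are defined over it. Then, for $\sigma\in\mm{Aut}(k/k_0)$, the subvarieties $W$ and $\sigma W$ have the same image in $H_1(\wt Y,\RR)$.

{\it Step 2: Choice of the point.} Since $\Omega$ is non-degenerate on $F$, equation \eqref{e.period} shows that $v\mapsto Z_v|_{F^*}$ is injective on $\g f_F$. Choose disjoint non-empty open sets $O_1,\ldots,O_r\subset F^*$, with $r\ge1$, such that for no non-zero $v\in\g f_F$ does $Z_v$ have a zero in every $O_j$.

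Pick a $k$-point in each $O_j$, and a rational map $F\dashrightarrow\mathbb A^{\dim F}$ which is \'etale at these points and sends them to $0$. Enlarge $k_0$ so that this map is defined over it. By Hilbert's irreducibility theorem \cite[Chapter 9]{La}, there are $k_0$-points arbitrarily close to $0$ whose fibre is irreducible over $k_0$. Such a fibre meets every $O_j$. We thus obtain $\wt z\in F(k)\cap O_1$ and $\sigma_j\in\mm{Aut}(k/k_0)$ with $\sigma_j\wt z\in O_j$. Let $z$ be the image of $\wt z$ in $Y$.

{\it Step 3: The point is as required.} Suppose not. Then $z$ lies in a special manifold contained in $Y$, of dimension less than $\dim F$. Let $W$ be the component through $\wt z$ of its inverse image in $\wt Y$. By Corollary \ref{relative}, some non-zero $v\in\g f_F$ is normal to $W$. So the closed form $g(v,\cdot)$ vanishes on $W$. By Step 1, it is exact on $W_j=\sigma_jW$.

By Lemma \ref{constructible}, $W_j$ is a finite covering of a special manifold. So it is a leaf, and it contains a compact connected Lagrangian submanifold $A$ by Proposition \ref{fibration}. The holomorphic function $Z_v$ is constant on $A$, so $v$ is orthogonal to $J\,TA$ by \eqref{e.period}. At a maximum on $A$ of a primitive of $g(v,\cdot)$, the field $v$ is also orthogonal to $TA$. It is thus normal to $W_j$ at that point, hence everywhere on $W_j$, being parallel. As $\xi$ is tangent to $W_j$, we get $Z_v=0$ on $W_j$. In particular $Z_v(\sigma_j\wt z)=0$ for every $j$, contrary to the choice of the $O_j$.
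\end{proof}

\begin{thm}\label{generic}
Let $D\subset M_{t_1}$ be a non-empty set of dimension $d$, definable over $(t,a)$. Then $D$ has a $k$-point which lies in no $(t,a)$-definable subset of $M_{t_1}$ of dimension less than $d$.
\end{thm}
\begin{proof}
Choose $m>\dim M_{t_0}$. Write $D$ as the fibre over $a$ of a $t$-definable set $\bb D\subset M_{t_0}\times M_{t_1}$. The $m$-fold fibre product of $\bb D$ over $M_{t_0}$ is a special subset of $M_{t_0}\times M_{t_1}^m$. It contains a special manifold $Y$ with $\dim Y_a=md$. Let $z=(a,y_1,\ldots,y_m)$ be given by Proposition \ref{point}.

Suppose that each $y_j$ lies in the fibre over $a$ of a $t$-definable set $\bb D_j$, this fibre having dimension less than $d$. Then $z$ lies in a special manifold $W$ contained in the fibre product of the $\bb D_j$. As $W$ is irreducible,
\[
\dim W\le\dim M_{t_0}+\dim W_a\le\dim M_{t_0}+m(d-1)<md.
\]
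This is a contradiction, so one of the $y_j$ has the required property.
\end{proof}

\begin{cor}\label{rich}
The structures $\g D(k)$ and $\g B(k)$ are rich.
\end{cor}
\begin{proof}
Let $a$ be a finite tuple in $\g M^\flat$ and let $y\in\g U^\flat$. Let $t_0$ and $t_1$ be their local eigenvalues, so that $a\in M_{t_0}$ and $y\in M_{t_1}$. The entries of $t_0$ lie in $\g M$. By Corollary \ref{kummer}, after moving $y$ by an automorphism of $\g U$ fixing $a$, so do those of $t_1$. Put $t=(t_0,t_1)$.

Among the $(t,a)$-definable subsets of $M_{t_1}$ containing $y$, choose $D$ of least dimension $d$, and then with the fewest components of dimension $d$. If $D'$ is any $(t,a)$-definable set containing $y$, then $D\sm D'$ has dimension less than $d$. The point of Theorem \ref{generic} therefore lies in every such $D'$. It realizes the type of $y$ over $(t,a)$.
\end{proof}

\section{Conclusions}\label{s.conclusions}

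\begin{thm}[The Riemann--Hilbert equivalence over $C$]\label{main}
Let $k\subset\CC$ be a countable algebraically closed field, and let $C\supset k$ be any algebraically closed field. There exist $C$-linear tensor equivalences
\[
\Phi_X:\mcrs(X_C/C)\arou\sim\loc(X,C),
\]
one for each smooth connected quasi-projective $k$-variety $X$, and a group isomorphism $e:C/\ZZ\to C^\times$, with the following properties.
\begin{enumerate}[(1)]
\item The $\Phi_X$ commute with inverse images along all $k$-morphisms, compatibly with composition. In particular they preserve the fibres at $k$-points.
\item For all $E$ and $i$, we have $\dim H^i_{\rm dR}(X_C,E)=\dim H^i(X(\CC),\Phi_XE)$.
\item If $X$ is a curve and $E$ has exponents $\alpha_1,\ldots,\alpha_n$ at a point at infinity, then the local monodromy of $\Phi_XE$ there has eigenvalues $e(\alpha_1),\ldots,e(\alpha_n)$.
\end{enumerate}
\end{thm}
\begin{proof}
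By Lemma \ref{dictionary} and the relations (R4) and (R5), we need an isomorphism $\g D(C)\simeq\g B(C)$ which is the identity on $C$. For uncountable $C$, this is Proposition \ref{uncountable}. If $C$ is countable, we embed it in $\CC$ over $k$ and replace $k$ by $C$. Corollaries \ref{criterion} and \ref{rich} then give an isomorphism, which fixes the constants.
\end{proof}

\begin{rmk}
Both categories satisfy descent for the Zariski topology. By (1), the equivalences therefore extend, with their compatibility with inverse images, to smooth varieties which are not quasi-projective.
\end{rmk}

Write $\pi^{\rm rs}(X_C,x)$ for the Tannakian group of $\mcrs(X_C/C)$ at $x$, and $\Gamma^{\rm aff}_C$ for the affine envelope over $C$ of an abstract group $\Gamma$.

\begin{cor}
There are isomorphisms
\[
\pi^{\rm rs}(X_C,x)\simeq\pi_1(X(\CC),x)^{\rm aff}_C,
\]
natural in the pointed $k$-variety $(X,x)$. In particular, a linear algebraic group $G$ over $C$ is the differential Galois group of a regular-singular connection on $X_C$ if and only if there is a homomorphism $\pi_1(X(\CC),x)\to G(C)$ with Zariski dense image. \qed
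\end{cor}

This answers the question of Bell and Wibmer, and contains \cite[Conjecture 1.1]{BW}. The next consequence does not mention connections. Recall that, by Serre's examples, conjugate varieties may have non-isomorphic fundamental groups.

\begin{cor}
Let $X$ be defined over $\ov\QQ$ and let $\sigma\in\mm{Gal}(\ov\QQ/\QQ)$. The fundamental groups of $X(\CC)$ and $(\sigma X)(\CC)$ have isomorphic affine envelopes over $\ov\QQ$.
\end{cor}
\begin{proof}
Conjugation of connections and Theorem \ref{main} give a $\sigma$-semilinear tensor equivalence $\loc(X,\ov\QQ)\to\loc(\sigma X,\ov\QQ)$, compatible with fibres. Compose it with the action of $\sigma^{-1}$ on coefficients.
\end{proof}

\section{Connections with parameters in a complete local ring}\label{s.parameters}

Let $R$ be a complete local noetherian $C$-algebra with maximal ideal $\g r$ and residue field $C$, and put $R_n=R/\g r^{n+1}$. Choose a smooth projective compactification $\ov X$ of $X$ whose boundary $\partial X$ has simple normal crossings. Let $\mcrs(X_R/R)$ be the category of coherent modules with $R$-linear integrable connection on $X_R$ which extend to coherent logarithmic connections on $\ov X_R$. No flatness is assumed.

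\begin{thm}
There is an $R$-linear tensor equivalence between $\mcrs(X_R/R)$ and the category of representations of $\pi_1(X(\CC))$ on finite $R$-modules.
\end{thm}
\begin{proof}
We follow the method of \cite{HdS} and \cite[\S\S9--10]{HdST}. Let $\cc C$ be the category of systems $(E_n)$, where $E_n$ is an object of $\mcrs(X_C/C)$ with an action of $R_n$, and $E_{n+1}/\g r^{n+1}\simeq E_n$. By Theorem \ref{main} and the completeness of $R$, the tensor category $\cc C$ is equivalent to the category of representations in the statement. We must show that the reduction functor $\mcrs(X_R/R)\to\cc C$ is an equivalence.

First, a coherent module with connection on $X_R$ which vanishes along the closed fibre is zero. Indeed, its restriction to each fibre of $X_R\to\mm{Spec}\,R$ is locally free. So its support is the inverse image of a subset of $\mm{Spec}\,R$, and restriction to a constant section shows that this subset is closed. By Krull's intersection theorem, the remark applies to the image of an arrow whose reductions all vanish. Hence reduction is faithful.

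Fix a set of representatives of $C/\ZZ$. The Deligne extension $E\mapsto\ov E$ with exponents in this set is an exact $C$-linear functor \cite[II.5.4]{De70}. For $(E_n)\in\cc C$, the $\ov E_n$ thus form a compatible system on the schemes $\ov X_{R_n}$. By Grothendieck's existence theorem, it comes from a coherent module on $\ov X_R$. The logarithmic connection algebraizes too, being a linear splitting of the sequence of logarithmic principal parts. Restricting to $X_R$, we get a functor $\Theta:\cc C\to\mcrs(X_R/R)$ which is a right inverse of reduction. It remains to see that $\Theta$ is essentially surjective.

Let $\cc E$ be a logarithmic model of $E\in\mcrs(X_R/R)$, and put $E_n=E/\g r^{n+1}$. At the generic points of $\partial X_C$, the eigenvalues of the residues of $\cc E/\g r^{n+1}$ do not depend on $n$. By \cite[Proposition 4.4]{HdST}, applied at these points, there is an integer $\delta$, independent of $n$, such that the identity of $E_n$ extends there to an arrow
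\[
\cc E/\g r^{n+1}\aro\ov E_n(\delta\,\partial X).
\]
It extends everywhere, since the target is locally free on $\ov X_C$. These arrows algebraize and give $E\to\Theta((E_n))$, which is an isomorphism modulo every power of $\g r$. Its kernel and cokernel vanish along the closed fibre, so they are zero.
\end{proof}

\end{document}
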